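\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathscr{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\addtolength{\parskip}{1ex}

\title[Interlacing and Calder\'on-Zygmund theory]{Eigenvalue interlacing \\
and noncommutative Calder\'on-Zygmund theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the weak type $(1,1)$ inequality of Cadilhac,
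Conde-Alonso and Parcet for Calder\'on-Zygmund operators on matrix-valued
functions. The bad part of the function is estimated as a whole, by one
induction which rests on the interlacing of eigenvalues. No off-diagonal terms
appear. Since those terms were the only reason to impose an $L_2$ condition on
the kernel, the proof works under the classical H\"ormander condition, for
kernels of convolution type or not. A variant covers nondoubling measures, and
the $L_1$ endpoint for spectral Schur and Fourier multipliers follows by
transference.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Endpoint estimates for multipliers on nonabelian groups are often transferred
from Euclidean singular integrals acting on matrix-valued functions. Examples
of this method include the BMO bounds for Mikhlin multipliers in group von
Neumann algebras \cite{JMP} and, in operator theory, the solution of the
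Nazarov-Peller conjecture \cite{CPSZ}. This paper is about the inequality which
is transferred at $p=1$.

Let $\mu$ be a Radon measure on $\R^d$. By a CZ operator we mean a bounded
operator $T$ on $L_2(\mu)$ with a kernel $k$, locally integrable off the
diagonal, such that $Th(x)=\int k(x,y)h(y)\,d\mu(y)$ for bounded compactly
supported $h$ and almost every $x\notin\supp h$. It acts entrywise on functions
$f:\R^d\to M_m$, with the same $L_2$ norm. Write $\tr\{|A|>\lambda\}$ for the
number of singular values of $A$ above $\lambda$. One asks for
\begin{equation}\tag{W$L_1$}\label{WL1}
\sup_{\lambda>0}\,\lambda\int\tr\big\{|Tf(x)|>\lambda\big\}\,d\mu(x)
\le C\int\tr|f(x)|\,d\mu(x)\qquad(f\in L_1\cap L_2)
\end{equation}
with $C$ independent of $m$. The known proofs may be sorted by what they
require of the kernel.

\begin{itemize}
\item[\textbf{i)}] \textbf{Lipschitz regularity.} Parcet \cite{Parcet} proved
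\eqref{WL1} for Lebesgue measure by means of Cuculescu's projections \cite{Cuc}
and a pseudolocalization theorem. Cadilhac \cite{Cad} shortened the argument.

\item[\textbf{ii)}] \textbf{The $L_2$-H\"ormander condition.} Cadilhac,
Conde-Alonso and Parcet \cite[Theorem A]{CCP} removed pseudolocalization and
assumed only that
\begin{equation}\tag{H$_2$}\label{H2}
\sup_{Q\ \mathrm{dyadic}}\ \sum_{j\ge1}\ \sup_{y\in Q}
\Big(|C_{Q,j}|\int_{C_{Q,j}}|k(x,y)-k(x,c_Q)|^2\,dx\Big)^{\frac12}<\infty.
\end{equation}
Here $c_Q$ is the center of $Q$ and
$C_{Q,j}=\{2^j\ell(Q)\le|x-c_Q|\le2^{j+1}\ell(Q)\}$; see also \cite{HLX}. Theirs
is the simplest earlier proof we know. It splits the bad part into diagonal
atoms, which are treated classically, and off-diagonal atoms. The latter need a
row/column factorization, H\"older's inequality for Schatten norms, and
Cauchy-Schwarz inequalities on each annulus and over all cubes.

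\item[\textbf{iii)}] \textbf{Conditions of $L_1$ type.} Lai and Xu \cite{LX}
reached a class of such conditions by refining the decomposition. Hong, Wang,
Wang and Xu \cite{HWWX} obtained \eqref{WL1} and maximal inequalities under
H\"ormander's condition for convolution kernels, using a dyadic expansion of
the kernel and a factorization of the off-diagonal sums. They leave general
kernels open.
\end{itemize}

We keep the decomposition $f=g+b$ of \cite{CCP}, but we do not break $b$ into
atoms. Passing from a cube to its children compresses $b$ to a smaller
subspace, and the atom of \cite{CCP} is the piece which is cut off. If $A'$
denotes a compression of $A$, estimating atoms amounts to estimating
$\|A-A'\|_1$. An induction only needs $\|A\|_1-\|A'\|_1$, which can be much
smaller. For instance,
\[
A=\begin{pmatrix}1&t\\t&t^2\end{pmatrix},\quad
A'=\begin{pmatrix}0&0\\0&t^2\end{pmatrix}
\qquad\text{give}\qquad
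\|A-A'\|_1\ge2|t|,\quad\|A\|_1-\|A'\|_1=1.
\]
Whenever $A$ is bounded below, interlacing controls this difference of norms
without reference to the off-diagonal entries. And $b$ is bounded below for
positive $f$, simply because $g$ is bounded. This observation replaces the
diagonal and the off-diagonal estimates at once. Let $Q^*$ be the closed cube
with center $c_Q$ and side $4\sqrt d\,\ell(Q)$.

\begin{ltheorem}\label{thmA}
Let $T$ be a \emph{CZ} operator on $(\R^d,dx)$ such that
\begin{equation}\tag{H$_1$}\label{H1}
H=\sup_{Q\ \mathrm{dyadic}}\ \sup_{y\in Q}
\int_{\R^d\setminus Q^*}|k(x,y)-k(x,c_Q)|\,dx<\infty.
\end{equation}
Then \eqref{WL1} holds for every $m$ with $C=C_d(\|T\|_{2\to2}+H)$.
\end{ltheorem}

The annuli $C_{Q,j}$ cover $\R^d\setminus Q^*$, so \eqref{H2} implies
\eqref{H1} and Theorem \ref{thmA} contains \cite[Theorem A]{CCP}.
H\"ormander's condition
$\sup_{y,z}\int_{|x-z|>2|y-z|}|k(x,y)-k(x,z)|\,dx<\infty$ also implies
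\eqref{H1}. Whether it suffices was asked in \cite[Remark 5.5]{Parcet} and
\cite[Remark 2.4]{CCP}, and to our knowledge the answer is new for
nonconvolution kernels.

The method also applies when $\mu$ has polynomial growth
$\mu(B(x,r))\lesssim r^n$. As in \cite[Theorem B]{CCP}, the hypothesis is then
phrased in terms of the atoms $Q$, the balls $B_Q$ and the constant $\alpha$ of
the filtration from \cite{CP}, which we recall in Theorem \ref{thmCP}.

\begin{ltheorem}\label{thmB}
Let $\mu$ have $n$-polynomial growth and let $T$ be a \emph{CZ} operator on
$(\R^d,\mu)$ with $|k(x,y)|\lesssim|x-y|^{-n}$ and
\[
H=\sup_{Q\ \mathrm{atom}}\ \sup_{y\in Q}
\int_{\R^d\setminus\alpha B_Q}|k(x,y)-k(x,c_{B_Q})|\,d\mu(x)<\infty.
\]
Then \eqref{WL1} holds with $C$ independent of $m$.
\end{ltheorem}

In \cite{CCP} this is proved under an annular $L_2$ condition. That condition
is printed with $y\in B_Q$, but the proof there applies it to all $y\in Q$ on
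the annuli outside $\alpha B_Q$. Read in this way, it implies ours.

Finally we recover \cite[Theorem C]{CCP}. Let $\G$ be a locally compact group.
An $n$-dimensional conditionally negative length is a function
$\psi=|\gamma|^2$, where $\gamma:\G\to\R^n$ is continuous and
$\gamma(st)=\gamma(s)+O_s\gamma(t)$ for an orthogonal representation $O$.
Given $M:\G\to\C$, the Schur multiplier $S_M$ multiplies the kernel $A(s,t)$ of
an operator on $L_2(\G)$ by $M(st^{-1})$. The Fourier multiplier $T_M$
multiplies Fourier coefficients in the group von Neumann algebra
$\mathcal L(\G)$ by $M$.

\begin{ltheorem}\label{thmC}
Let $\psi$ be as above and let $\sigma:[0,\infty)\to\C$ satisfy
$|\sigma^{(l)}(r)|\lesssim r^{-l}$ for $r>0$ and $0\le l\le[n/2]+1$. Then the
following maps are bounded, uniformly under matrix amplification:
\begin{itemize}
\item[\emph{i)}] $S_{\sigma\circ\psi}:S_1(L_2(\G))\to S_{1,\infty}(L_2(\G))$;
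\item[\emph{ii)}] $T_{\sigma\circ\psi}:L_1(\mathcal L(\G))\to
L_{1,\infty}(\mathcal L(\G))$, if $\G$ is discrete and amenable.
\end{itemize}
\end{ltheorem}

Here we only combine Theorem \ref{thmA} with standard transference. Tian
\cite{Tian} has recently treated H\"ormander-Mikhlin Schur multipliers of
non-Toeplitz type by a different method, based on polynomial interpolation over
a tree of blocks.

Section \ref{sec1} contains the estimates for the bad part. Theorems
\ref{thmA} and \ref{thmB} are deduced in Section \ref{sec2}, and Theorem
\ref{thmC} in Section \ref{sec3}. The whole proof of Theorem \ref{thmA},
including the constructions we borrow from earlier work, consists of Section
\ref{sec1} up to Lemma \ref{lemReg} and Section \ref{sec2} up to Remark
\ref{remAlg}.

\section{\bf Calder\'on-Zygmund decompositions and compressions}\label{sec1}

Let $\D_0,\dots,\D_N$ be successively finer countable partitions of a measure
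space $(\Omega,\mu)$ into cells of finite positive measure, and let $\E_j$
average over the cells of $\D_j$. Cells of different generations are regarded
as different. We write $\widehat Q$ for the parent of $Q$ and $\ch(Q)$ for the
set of its children, which is empty for $Q\in\D_N$. The relation $S\prec Q$
means that $S$ is a descendant of $Q$, and $S\preceq Q$ also allows $S=Q$. Put
$\varphi=\int\tr(\cdot)\,d\mu$. Norms $\|\cdot\|_p$ refer to $\tr$ for matrices
and to $\varphi$ for matrix-valued functions.

Fix $\lambda>0$ and a positive $f:\Omega\to M_m$ which is constant on the cells
of $\D_N$ and vanishes on all but finitely many of them. Let $f_j=\E_jf$.
Cuculescu's projections \cite{Cuc} are defined by $q_{-1}=1$ and
\[
p_j=1_{(\lambda,\infty)}(q_{j-1}f_jq_{j-1}),\qquad q_j=q_{j-1}-p_j
\qquad(0\le j\le N).
\]
Thus $p_0,\dots,p_N$ and $q=q_N$ are orthogonal projections with sum $1$, and
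$p_j,q_j$ are constant on the cells of $\D_j$. By the spectral theorem
\begin{equation}\label{eqCuc}
q_{j-1}f_jq_{j-1}=p_jf_jp_j+q_jf_jq_j,\qquad
q_jf_jq_j\le\lambda q_j,\qquad p_jf_jp_j\ge\lambda p_j.
\end{equation}
The last inequality gives
\begin{equation}\label{eqSum}
\lambda\sum_j\varphi(p_j)\le\sum_j\varphi(p_jf)\le\|f\|_1.
\end{equation}
Following \cite{CCP}, we set
\[
g=qfq+\sum_jp_jf_jp_j\qquad\text{and}\qquad b=f-g,
\]
so that $g\ge0$ and $\|g\|_1=\|f\|_1$. For $Q\in\D_j$, let $\pi_Q$ be the value
of $p_j$ on $Q$, let $\pi_Q^\perp=1-\pi_Q$, and define
\[
b^Q=1_Q\,q_{j-1}\,b\,q_{j-1}.
\]
Then $b=\sum_{Q\in\D_0}b^Q$. Both $\pi_Q$ and $b^Q$ vanish when $f$ vanishes on
$Q$, so all our sums over cells are finite.

\begin{lemma}\label{lemB}
Every cell $Q$ satisfies
\[
\int b^Q\,d\mu=0\qquad\text{and}\qquad
\pi_Q^\perp\,b^Q\,\pi_Q^\perp=\sum_{S\in\ch(Q)}b^S.
\]
\end{lemma}

\begin{proof}
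We have
$q_{j-1}bq_{j-1}=\sum_{l\ge j}(q_{l-1}fq_{l-1}-q_lfq_l-p_lf_lp_l)$, and $\E_l$
kills the $l$-th term by \eqref{eqCuc}. The second identity follows from
$(1-p_j)q_{j-1}=q_j$, together with $qbq=0$ when $j=N$.
\end{proof}

The only other tool is a trace form of Cauchy's interlacing theorem.

\begin{lemma}\label{lemInt}
Let $A$ be a selfadjoint matrix with $A\ge-s$, where $s\ge0$, and let $\pi$ be
a projection. Then
\[
\|A\|_1\le\|\pi^\perp A\pi^\perp\|_1+\tr(\pi A)+2s\tr\pi.
\]
\end{lemma}

\begin{proof}
Let $A'=\pi^\perp A\pi^\perp$, $e=1_{(-\infty,0)}(A)$ and
$e'=e\wedge\pi^\perp$. Counting dimensions gives $\tr(e-e')\le\tr\pi$. Hence
the negative parts of $A$ and $A'$ satisfy
\[
\tr A_-=-\tr(e'A')-\tr\big((e-e')A\big)\le\tr A'_-+s\tr\pi.
\]
Now use $\|X\|_1=\tr X+2\tr X_-$ for $X=A$ and $X=A'$.
\end{proof}

\subsection{Regular filtrations}\label{subReg}

Assume that $f_0\le\lambda$ and that $\mu(\widehat Q)\le\rho\,\mu(Q)$ for some
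$\rho\ge1$ and all $Q\notin\D_0$. Then $p_0=0$, and \eqref{eqCuc} gives
$qfq\le\lambda q$ and
$p_jf_jp_j\le\rho\,p_jf_{j-1}p_j\le\rho\lambda p_j$ for $j\ge1$. Therefore
\begin{equation}\label{eqOrder}
0\le g\le\rho\lambda\qquad\text{and}\qquad-\rho\lambda\le b\le f.
\end{equation}
Fix a point $c_Q$ in each cell. Consider the scalar weights
\begin{equation}\label{eqW}
w_Q=1_Q\tr\big(\pi_Q(f+2\rho\lambda)\big)\ge0,\qquad\text{for which}\qquad
\sum_Q\int w_Q\,d\mu\le(1+2\rho)\|f\|_1
\end{equation}
by \eqref{eqSum}. When tested against a scalar function, $b$ behaves like a
classical bad function with atoms of size $w_Q$.

\begin{lemma}\label{lemReg}
For every cell $R$ and every integrable $\kappa:R\to\R$,
\[
\Big\|\int\kappa\,b^R\,d\mu\Big\|_1
\le\sum_{Q\preceq R}\int_Q|\kappa-\kappa(c_Q)|\,w_Q\,d\mu.
\]
\end{lemma}

\begin{proof}
We argue by induction from generation $N$ upwards, so assume the statement for
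the children of $R$, if there are any. Since $b^R$ has mean zero, we may
subtract a constant and suppose that $\kappa(c_R)=0$. Since
$|s-t|=|s_+-t_+|+|s_--t_-|$ for real $s,t$, the right side for $\kappa$ is the
sum of the right sides for $\kappa_+$ and $\kappa_-$. So we may also suppose
that $\kappa\ge0$. By \eqref{eqOrder}, the matrix $A=\int\kappa\,b^R\,d\mu$
then satisfies $A\ge-\rho\lambda\int_R\kappa\,d\mu$ and
$\tr(\pi_RA)\le\int_R\kappa\tr(\pi_Rf)\,d\mu$. Lemma \ref{lemInt} with
$\pi=\pi_R$ and Lemma \ref{lemB} give
\[
\|A\|_1\le\sum_{S\in\ch(R)}\Big\|\int\kappa\,b^S\,d\mu\Big\|_1
+\int_R\kappa\,w_R\,d\mu.
\]
The last integral is the term $Q=R$, and the induction hypothesis supplies the
others.
\end{proof}

\subsection{Nonregular filtrations}

This subsection is used only for Theorem \ref{thmB}. We drop both assumptions
of \S\ref{subReg}, so $g$ is no longer controlled by $\lambda$. The usual
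remedy \cite{LMP,CL,CCP} is to average over parent cells and consider
\[
\widetilde g=qfq+\sum_{j\ge1}\E_{j-1}(p_jfp_j).
\]
A classical martingale computation \cite{Garsia} bounds it in $L_2$. Let
$a_j=\E_j(p_{j+1}fp_{j+1})$ for $j<N$ and $a_N=qfq$. Lemma \ref{lemB} gives
$\E_j\sum_{l\ge j}a_l=\E_j(q_jgq_j)=q_jf_jq_j\le\lambda$, whence
\begin{equation}\label{eqL2}
\|\widetilde g\|_2^2\le2\sum_j\varphi\Big(a_j\sum_{l\ge j}a_l\Big)
\le2\lambda\sum_j\varphi(a_j)\le2\lambda\|f\|_1.
\end{equation}

We keep the same $b$ as before. The lower bound needed in Lemma \ref{lemInt}
will come from medians over parent cells, which also serve in H\"anninen's
nondoubling oscillation formula \cite{Han}. Put
\[
F_Q=\int_Q\pi_Qf\pi_Q\,d\mu,\qquad u_Q=\frac{\tr F_Q}{\mu(Q)}\,1_Q,\qquad
v_Q=\sum_{S\in\ch(Q)}u_S,
\]
and $\widetilde w_Q=1_Q\tr(\pi_Q(f+6\lambda))+u_Q+3v_Q$. By \eqref{eqSum} we
have $\sum_Q\int\widetilde w_Q\,d\mu\le11\|f\|_1$.

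\begin{lemma}\label{lemNonreg}
For every cell $R$ and every integrable $\kappa:R\to\R$,
\[
\Big\|\int\kappa\,b^R\,d\mu\Big\|_1\le\sum_{Q\preceq R}\frac2{\mu(Q)}
\int_Q\int_Q|\kappa(y)-\kappa(z)|\,\widetilde w_Q(y)\,d\mu(y)\,d\mu(z).
\]
\end{lemma}

\begin{proof}
For $Q\in\D_j$ let $f^Q=1_Q(q_{j-1}fq_{j-1}-qfq)$. Then $f^Q\ge-\lambda$ and
$b^Q=f^Q-\sum_{S\preceq Q}1_SF_S/\mu(S)$. As in Lemma \ref{lemB},
$\pi_Q^\perp f^Q\pi_Q^\perp=\sum_{S\in\ch(Q)}f^S$. That lemma also gives
$\int f^Qd\mu=\sum_{S\preceq Q}F_S$, so that
\begin{equation}\label{eqCarl}
\sum_{S\prec Q}F_S=\int_Q(q_jfq_j-qfq)\,d\mu\le\lambda\mu(Q).
\end{equation}
Choose a median $\theta_Q$ of $\kappa$ on each $Q\preceq R$. This means that
each of the inequalities $\kappa\ge\theta_Q$ and $\kappa\le\theta_Q$ holds on
at least half of $Q$. Define
\[
A_R=\int\kappa f^R\,d\mu-\theta_RF_R-\sum_{S\prec R}\theta_{\widehat S}F_S.
\]
We claim that, for every $\kappa$ and every choice of medians,
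\begin{equation}\label{eqClaim}
\|A_R\|_1\le\sum_{Q\preceq R}\int_Q|\kappa-\theta_Q|\,
\big[\tr(\pi_Q(f+6\lambda))+2v_Q\big]\,d\mu.
\end{equation}
The matrix $A_R$ is linear in the pair $(\kappa,\theta)$ and vanishes on
constants, and $(\theta_Q)_\pm$ is a median of $\kappa_\pm$. So we may argue by
induction as in Lemma \ref{lemReg} and suppose that $\theta_R=0$ and that
$\kappa$ and all the $\theta_Q$ are nonnegative. For $t>0$, the maximal cells
$Q\preceq R$ with $\theta_Q>t$ are disjoint, and $\kappa>t$ on at least half of
each. Applying \eqref{eqCarl} to them, we get
\[
\sum_{S\prec R}\theta_{\widehat S}F_S
=\int_0^\infty\sum_{S\prec R,\ \theta_{\widehat S}>t}F_S\,dt
\le2\lambda\int_0^\infty\mu\big(R\cap\{\kappa>t\}\big)\,dt
=2\lambda\int_R\kappa\,d\mu.
\]
Thus $A_R\ge-3\lambda\int_R\kappa\,d\mu$. Moreover
\[
\tr(\pi_RA_R)=\int_R\kappa\tr(\pi_Rf)\,d\mu,\qquad
\pi_R^\perp A_R\pi_R^\perp=\sum_{S\in\ch(R)}(A_S+\theta_SF_S),
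\]
and $\theta_S\tr F_S\le2\int\kappa\,u_S\,d\mu$. Lemma \ref{lemInt} and the
induction hypothesis now give \eqref{eqClaim}.

If $\kappa_S$ denotes the mean of $\kappa$ over $S$, then
\[
\int\kappa\,b^R\,d\mu-A_R
=(\theta_R-\kappa_R)F_R+\sum_{S\prec R}(\theta_{\widehat S}-\kappa_S)F_S,
\]
which has norm at most
$\sum_{Q\preceq R}\int|\kappa-\theta_Q|(u_Q+v_Q)\,d\mu$. Add this to
\eqref{eqClaim}. To conclude, note that for fixed $y$ we have
$|\kappa(y)-\theta_Q|\le|\kappa(y)-\kappa(z)|$ for $z$ in at least half of $Q$.
\end{proof}

\section{\bf Matrix-valued Calder\'on-Zygmund operators}\label{sec2}

We write $\varphi\{|u|>s\}=\int\tr\{|u(x)|>s\}\,d\mu(x)$. Weyl's inequality for
singular values reads
\begin{equation}\label{eqWeyl}
\varphi\{|u+v|>s+t\}\le\varphi\{|u|>s\}+\varphi\{|v|>t\}\qquad(s,t\ge0).
\end{equation}
By \eqref{eqWeyl} and Chebyshev's inequality in $L_2$, it suffices to prove
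\eqref{WL1} on a dense subspace of $L_1\cap L_2$. We take the finite sums of
matrix multiples of indicators of dyadic cubes, or of atoms in the nondoubling
case. Each such function is a combination of four positive ones with no larger
$L_1$ norm. So we fix a positive $f$ of this form and $\lambda>0$.

\subsection{Lebesgue measure}

Let $\D_0,\dots,\D_N$ be consecutive generations of dyadic cubes, the first so
coarse that $f_0\le\lambda$ and the last so fine that $f$ is constant on its
cubes. This is the setting of \S\ref{subReg} with $\rho=2^d$. Note that
$Q\subset R$ implies $Q^*\subset R^*$.

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
Normalize $\|T\|_{2\to2}+H=1$. As in \cite{Parcet,Cad}, the exceptional set of
the scalar theory is replaced by a projection $1-\zeta$, where
\begin{equation}\label{eqZeta}
\zeta(x)=\bigwedge_{Q:\,x\in Q^*}\pi_Q^\perp,\qquad
\varphi(1-\zeta)\le\sum_Q|Q^*|\tr\pi_Q\le(4\sqrt d)^d\,\frac{\|f\|_1}\lambda
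\end{equation}
by \eqref{eqSum}. At each point, $Tb-\zeta\,Tb\,\zeta$ has rank at most
$2\tr(1-\zeta)$. Hence
\[
\varphi\{|Tf|>2\lambda\}\le\frac{\|Tg\|_2^2}{\lambda^2}+2\varphi(1-\zeta)
+\frac{\|\zeta\,Tb\,\zeta\|_1}\lambda.
\]
Since $\|Tg\|_2^2\le\|g\|_2^2\le2^d\lambda\|f\|_1$ by \eqref{eqOrder}, only the
last term remains.

Fix $x$ outside a null set. If $x\in Q^*$, then $\zeta(x)\le\pi_Q^\perp$ and
Lemma \ref{lemB} gives
\[
\zeta(x)\,Tb^Q(x)\,\zeta(x)=\sum_{S\in\ch(Q)}\zeta(x)\,Tb^S(x)\,\zeta(x).
\]
Start from $b=\sum_{Q\in\D_0}b^Q$ and apply this identity as long as possible.
This expresses $\zeta(x)Tb(x)\zeta(x)$ as a sum of terms
$\zeta(x)Tb^R(x)\zeta(x)$ over disjoint cubes $R$ with $x\notin R^*$. For these
cubes $Tb^R(x)=\int k(x,y)b^R(y)\,dy$, and $x\notin Q^*$ whenever
$Q\preceq R$. Lemma \ref{lemReg} for the real and imaginary parts of
$k(x,\cdot)$ yields
\[
\|\zeta(x)\,Tb(x)\,\zeta(x)\|_1
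\le2\sum_{Q:\,x\notin Q^*}\int_Q|k(x,y)-k(x,c_Q)|\,w_Q(y)\,dy.
\]
Integrate in $x$. By \eqref{H1} and \eqref{eqW} we obtain
$\|\zeta\,Tb\,\zeta\|_1\le2(1+2^{d+1})\|f\|_1$.
\end{proof}

\begin{remark}\label{remAlg}
In Sections \ref{sec1} and \ref{sec2} one may replace $M_m$ by any von Neumann
algebra with a finite normal faithful trace. Rank then means the trace of the
support, and the dimension count in Lemma \ref{lemInt} is Kaplansky's formula
$e-e\wedge\pi^\perp\sim\pi-\pi\wedge e^\perp$. Semifinite algebras follow, since
step functions with values in corners of finite trace are dense in
$L_1\cap L_2$.
\end{remark}

\begin{remark}
The diagonal and off-diagonal atoms of \cite{CCP} on a cube $Q$ add up to
$b^Q-\sum_{S\in\ch(Q)}b^S$. According to \cite[Remark 2.4]{CCP}, one cannot
expect the sum of their $L_1$ norms to be controlled by $\|f\|_1$. We never use
these norms, because Lemma \ref{lemInt} is applied after integrating against
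the kernel.
\end{remark}

\subsection{Measures of polynomial growth}

The filtration in the statement of Theorem \ref{thmB} is due to Conde-Alonso
and Parcet. The following properties are contained in
\cite[Theorem A and Proposition 1.1]{CP} and in the construction which proves
them. Relations between sets hold up to $\mu$-null sets.

\begin{theorem}\label{thmCP}
If $\mu$ has $n$-polynomial growth, there are constants $\alpha,\beta>100$ and
increasing atomic $\sigma$-algebras $(\Sigma_j)_{j\in\mathbb Z}$ on $\supp\mu$,
which together generate $L_\infty(\mu)$, such that:
\begin{itemize}
\item[\emph{i)}] Each atom $Q$ comes with a ball $B_Q$ centered at a point of
$Q$, which satisfies $B_Q\subset Q\subset28B_Q$ and
$\mu(\alpha B_Q)\le\beta\mu(B_Q)$.
\item[\emph{ii)}] If $Q\subsetneq\widehat Q$, then
$r(B_Q)\le\frac12r(B_{\widehat Q})$ and, uniformly in $Q$ and $y\in Q$,
\[
\int_{\alpha B_{\widehat Q}\setminus56B_Q}\frac{d\mu(x)}{|x-y|^n}\lesssim1.
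\]
\item[\emph{iii)}] The ancestors of any atom cover $\supp\mu$.
\end{itemize}
\end{theorem}

Now let $Q^*=\alpha B_Q$. Then $\mu(Q^*)\le\beta\mu(Q)$, and
$Q^*\subset\widehat Q^*$ because $28+\alpha/2\le\alpha$.

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
By iii), $f$ is supported in an atom $Q_0$. We take it so large that the mean
of $f$ over $Q_0$ is at most $\lambda$ if $\mu$ is infinite, and that
$\mu(\R^d)\le2\mu(Q_0)$ if $\mu$ is finite. Let $\D_0\ni Q_0,\dots,\D_N$ be
consecutive generations of atoms, with $f$ constant on those of $\D_N$. Define
$\zeta$ as in \eqref{eqZeta}, so that
$\lambda\varphi(1-\zeta)\le\beta\|f\|_1$. The last paragraph of the previous
proof, with Lemma \ref{lemNonreg} in place of Lemma \ref{lemReg}, gives
\[
\|\zeta\,Tb\,\zeta\|_1\le4\sum_Q\Big(\sup_{y,z\in Q}
\int_{\R^d\setminus Q^*}|k(x,y)-k(x,z)|\,d\mu(x)\Big)\int\widetilde w_Q\,d\mu
\le88H\|f\|_1.
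\]
Hence $\lambda\varphi\{|Tb|>\lambda\}\lesssim\|f\|_1$. For the good part, write
\[
g=p_0f_0p_0+\widetilde g+\sum_{S\prec Q_0}h_SF_S,\qquad
h_S=\frac{1_S}{\mu(S)}-\frac{1_{\widehat S}}{\mu(\widehat S)}.
\]
The first term vanishes if $\mu$ is infinite. If $\mu$ is finite, then
\[
\varphi\{|T(p_0f_0p_0)|>0\}\le\mu(\R^d)\tr\pi_{Q_0}\le2\|f\|_1/\lambda.
\]
The second term is handled by \eqref{eqL2} and Chebyshev's inequality. Since
$\sum_S\tr F_S\le\|f\|_1$, the third only requires the scalar bound
$\|Th_S\|_1\lesssim1$ for $S\subsetneq\widehat S$. Outside $\widehat S^*$, the
integral of $|Th_S|$ is at most $2H$. For every atom $Q$, and in particular for
$S$ and $\widehat S$, $L_2$ boundedness gives
$\int_{Q^*}|T1_Q|\,d\mu\le\sqrt\beta\,\|T\|_{2\to2}\,\mu(Q)$. Finally, the size
condition and ii) give
$\int_{\widehat S^*\setminus S^*}|T1_S|\,d\mu\lesssim\mu(S)$. We conclude by
\eqref{eqWeyl}.
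\end{proof}

\section{\bf Schur and Fourier multipliers}\label{sec3}

We work throughout with $M_m$-valued kernels and Fourier coefficients. No
constant depends on $m$.

\subsection{Proof of Theorem \ref{thmC} i)}

Let $a(s)=\gamma(s^{-1})$. The cocycle law gives
$\psi(st^{-1})=|a(s)-a(t)|^2$. So $S_{\sigma\circ\psi}$ has symbol
$\Phi(a(s)-a(t))$, where $\Phi(\xi)=\sigma(|\xi|^2)$ satisfies
$|\partial^\nu\Phi(\xi)|\lesssim|\xi|^{-|\nu|}$ for $\xi\neq0$ and
$|\nu|\le[n/2]+1$. We use a classical fact about such symbols, from the proof
of \cite[Theorem 2.5]{Hor}; see also \cite[Theorem 6.2.7]{Graf}. If
$\sum_j\phi(2^{-j}\xi)=1$ is a smooth dyadic partition of unity on
$\R^n\setminus\{0\}$, then the functions
$\Phi(\xi)\sum_{|j|\le J}\phi(2^{-j}\xi)$ are Fourier transforms of integrable
kernels which satisfy H\"ormander's condition uniformly in $J$.

Add $\sigma(0)e^{-J|\xi|^2}$ to the $J$-th function, and then truncate its
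kernel with an $L_1$ error below $1/J$. This produces compactly supported
$K_J\in L_1(\R^n)$ with uniformly bounded H\"ormander constants, such that
$\widehat K_J\to\Phi$ boundedly at every point of $\R^n$. Let $S_J$ be the
Schur multiplier with symbol $\widehat K_J(a(s)-a(t))$.

We now use Calder\'on's transference \cite{Cal}. Let $U_x$ be the unitary of
multiplication by $e^{2\pi i\langle x,a(\cdot)\rangle}$ on $L_2(\G;\C^m)$, and
suppose that $K_J$ is supported in $B(0,r)$. For $A\in S_1$ and $R>0$, put
$f(x)=1_{B(0,R+r)}(x)\,U_xAU_x^*$. Comparing kernels, we see that
$K_J*f(x)=U_xS_J(A)U_x^*$ for $|x|<R$. Theorem \ref{thmA} and Remark
\ref{remAlg} give
\[
R^n\,\lambda\tr\{|S_JA|>\lambda\}\le C\,(R+r)^n\,\|A\|_1
\]
with $C$ independent of $J$. Divide by $R^n$ and let $R\to\infty$. By dominated
convergence $S_JA\to S_{\sigma\circ\psi}A$ in $S_2$, and therefore
$\lambda\tr\{|S_{\sigma\circ\psi}A|>2\lambda\}\le C\|A\|_1$. \qed

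\subsection{Proof of Theorem \ref{thmC} ii)}

We compress to F\o lner sets, as in \cite{NR}. Let $\tau$ be the trace of
$M_m\otimes\mathcal L(\G)$. By density, we may assume that $f$ has finitely
many nonzero Fourier coefficients. Put $h=T_{\sigma\circ\psi}f$. Let $\Lambda$
run over a left F\o lner net and let $P$ project onto $\ell_2(\Lambda;\C^m)$.
The matrix of $f$ is $(\widehat f(st^{-1}))_{s,t}$, so
$PhP=S_{\sigma\circ\psi}(PfP)$. Writing $f=uv$ with
$\|u\|_2\|v\|_2=\|f\|_1$, we get
\[
\|PfP\|_{S_1}\le\|Pu\|_{S_2}\|vP\|_{S_2}=|\Lambda|\,\|f\|_1.
\]
For each $l\ge1$ there is a finite set $W\subset\G$ such that $|PhP|^{2l}$ and
$|h|^{2l}$ have the same $(s,s)$ entry whenever $Ws\subset\Lambda$. Hence
$|\Lambda|^{-1}\tr|PhP|^{2l}\to\tau(|h|^{2l})$. The spectral distributions of
$|PhP|^2$ on $\ell_2(\Lambda;\C^m)$, divided by $|\Lambda|$, have mass $m$ and
are supported in $[0,\|h\|_\infty^2]$. They therefore converge weakly to that
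of $|h|^2$. Since $(\lambda^2,\infty)$ is open, part i) gives
\[
\lambda\,\tau\{|h|>\lambda\}
\le\liminf_\Lambda\frac{\lambda}{|\Lambda|}\tr\{|PhP|>\lambda\}
\lesssim\|f\|_1.
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Cad} L. Cadilhac, \emph{Weak boundedness of Calder\'on-Zygmund
operators on noncommutative $L_1$-spaces}, J. Funct. Anal. 274 (2018),
769--796.

\bibitem{CCP} L. Cadilhac, J. M. Conde-Alonso and J. Parcet, \emph{Spectral
multipliers in group algebras and noncommutative Calder\'on-Zygmund theory},
J. Math. Pures Appl. 163 (2022), 450--472.

\bibitem{Cal} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant
operators}, Proc. Nat. Acad. Sci. USA 59 (1968), 349--353.

\bibitem{CPSZ} M. Caspers, D. Potapov, F. Sukochev and D. Zanin, \emph{Weak
type commutator and Lipschitz estimates: resolution of the Nazarov-Peller
conjecture}, Amer. J. Math. 141 (2019), 593--610.

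\bibitem{CL} J. M. Conde-Alonso and L. D. L\'opez-S\'anchez,
\emph{Operator-valued dyadic harmonic analysis beyond doubling measures},
arXiv:1412.4937.

\bibitem{CP} J. M. Conde-Alonso and J. Parcet, \emph{Nondoubling
Calder\'on-Zygmund theory: a dyadic approach}, J. Fourier Anal. Appl. 25
(2019); numbering as in arXiv:1604.03711.

\bibitem{Cuc} I. Cuculescu, \emph{Martingales on von Neumann algebras},
J. Multivariate Anal. 1 (1971), 17--27.

\bibitem{Garsia} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on
Recent Progress}, Benjamin, 1973.

\bibitem{Graf} L. Grafakos, \emph{Classical Fourier Analysis}, 3rd ed.,
Springer, 2014.

\bibitem{Han} T. S. H\"anninen, \emph{Remark on median oscillation
decomposition and dyadic pointwise domination}, Houston J. Math. 43 (2017).

\bibitem{HLX} G. Hong, X. Lai and B. Xu, \emph{Maximal singular integral
operators acting on noncommutative $L_p$-spaces}, arXiv:2009.03827.

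\bibitem{HWWX} G. Hong, L. Wang, X. Wang and B. Xu, \emph{Noncommutative
maximal weak type $(1,1)$ estimates for convolution operators under
$L_1$-H\"ormander conditions}, arXiv:2610.25761.

\bibitem{Hor} L. H\"ormander, \emph{Estimates for translation invariant
operators in $L^p$ spaces}, Acta Math. 104 (1960), 93--140.

\bibitem{JMP} M. Junge, T. Mei and J. Parcet, \emph{Smooth Fourier multipliers
on group von Neumann algebras}, Geom. Funct. Anal. 24 (2014), 1913--1980.

\bibitem{LX} X. Lai and L. Xu, \emph{Noncommutative weak type $(1,1)$ estimates
for Calder\'on-Zygmund operators with a class of $L_1$-integral conditions},
arXiv:2512.06843.

\bibitem{LMP} L. D. L\'opez-S\'anchez, J. M. Martell and J. Parcet,
\emph{Dyadic harmonic analysis beyond doubling measures}, Adv. Math. 267
(2014), 44--93.

\bibitem{NR} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier multipliers
into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. 63
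(2011), 1161--1187.

\bibitem{Parcet} J. Parcet, \emph{Pseudo-localization of singular integrals and
noncommutative Calder\'on-Zygmund theory}, J. Funct. Anal. 256 (2009),
509--593.

\bibitem{Tian} Y. Tian, \emph{Weak $(1,1)$ Schur multipliers and the
H\"ormander--Mikhlin--Schur theorem}, arXiv:2610.20339.

\end{thebibliography}

\end{document}
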